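\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\S{{\mathcal S}}
\def\T{{\mathcal T}}
\def\N{{\mathcal N}}
\def\V{{\mathcal V}}
\def\dd{{\mathbf d}}
\def\lap{\lessapprox}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\title[Growth of Sobolev norms for M-S and QMHD]{Growth of Sobolev norms for the Maxwell-Schr\"odinger system and Quantum Magneto-Hydrodynamics in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Maxwell-Schr\"odinger system on $\R^3$, with or without a defocusing power nonlinearity. Its solutions in $H^2\times H^{3/2}$ are global, and only upper bounds have been known for their growth. We prove that for a dense set of smooth data, arbitrarily small ones included, the $H^2$ norm of the wave function tends to infinity faster than $t^\theta$ for every $\theta<1/20$. Generic solutions grow at this rate along a sequence of times. We deduce polynomial growth of velocity moments for the Quantum Magnetohydrodynamic system.
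\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the large time behavior of solutions to the 3--D Maxwell-Schr\"odinger system in the Coulomb gauge,
\begin{equation}\label{eq:ms}
\left\{\begin{aligned}
&i\d_tu=-\tfrac12\Delta_Au+\phi u+\lambda|u|^{2(\gamma-1)}u,\\
&\Box A=\mathbb PJ(u,A),
\end{aligned}\right.
\qquad (u,A,\d_tA)(0)=(u_0,A_0,A_1).
\end{equation}
Here $\Delta_A=(\nabla-iA)^2$, $\Box=\d_t^2-\Delta$, $\rho=|u|^2$, $\phi=(-\Delta)^{-1}\rho$, $J=\RE(\bar u(-i\nabla-A)u)$, and $\mathbb P$ projects onto divergence free fields. We assume throughout that
\[
\lambda\in\{0,1\},\qquad \tfrac53\le\gamma\le2 .
\]
For $\lambda=0$ this is the classical Maxwell-Schr\"odinger system. For $\lambda=1$ it is the quantum plasma model of Antonelli, D'Amico and Marcati \cite{ADM}, with exponents ranging from the Fermi pressure to the cubic nonlinearity. The flow conserves the charge $\int\rho\,dx$ and the energy
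\[
\mathcal E(u,A)=\int\frac12|(\nabla-iA)u|^2+\frac12|\d_tA|^2+\frac12|\nabla A|^2+\frac12|\nabla\phi|^2+\frac\lambda\gamma|u|^{2\gamma}\,dx ,
\]
so that $u$ stays bounded in $H^1$.

For $\lambda=0$, global weak solutions were constructed by Guo, Nakamitsu and Strauss \cite{GNS}. Nakamura and Wada \cite{NW} proved that regular solutions are global, and Bejenaru and Tataru \cite{BT} obtained well-posedness in the energy space. For $\lambda=1$, local well-posedness in
\[
X:=\{(u_0,A_0,A_1)\in H^2\times H^{3/2}\times H^{1/2}:\ \diver A_0=\diver A_1=0\}
\]
is due to \cite{ADM}, where the control of the higher order norm for large times was left open. Antonelli, Marcati and Scandone \cite{AMS} then showed that these solutions are global. Their bound for the norm is polynomial in $t$ if $\gamma<2$, and is of the form $\exp(t^C)$ if $\gamma=2$.

It is natural to ask whether such bounds reflect a real phenomenon. The system is defocusing and is posed on $\R^3$, and for localized asymptotic data there are solutions that behave like free waves up to a long range phase \cite{Tsu,Shi,GV1,GV2}. One might therefore expect $\|u(t)\|_{H^2}$ to remain bounded, at least for small data. The existence of unbounded orbits for Hamiltonian equations with a coercive energy is a problem raised by Bourgain \cite{Bou}. For the cubic Schr\"odinger equation, arbitrarily large finite growth is known on $\mathbb T^2$ \cite{CKSTT,GK}, and slowly growing unbounded orbits are known on $\R\times\mathbb T^d$ \cite{HPTV}. Generic growth holds for the cubic Szeg\H o equation \cite{GG}, which is integrable. We are not aware of any result of this kind for \eqref{eq:ms}.

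We show that polynomial growth occurs for \eqref{eq:ms}, and that it is generic. For $k\ge2$ let $X^k$ be the space of data in $H^k\times H^k\times H^k$ with divergence free $A_0,A_1$, and let $X^\infty=\bigcap_kX^k$, with its Fr\'echet topology. Our first result says that a small solution can accelerate its charge to a large velocity $N$ in polynomial time.

\begin{thm}[Acceleration from small data]\label{th:1}
Let $0<\eps\le\frac1{100}$ and let $k$ be an integer with $2\le k\le\frac1{2\eps}$. For $N$ sufficiently large, set
\[
m=N^{-7/2-10\eps},\qquad T=\tfrac12N^{3+11\eps}(N^2-N^{6\eps}).
\]
There exists a datum in $X^\infty$, with $X^k$ norm at most $N^{-\eps/3}$, whose solution satisfies
\[
\int\rho(t)\,dx\le\frac32m,\qquad \int J_3(t)\,dx\ge\frac12mN\qquad\text{for all }t\in[T/2,T].
\]
\end{thm}

The $H^2$ norm of such a solution is at least of order $\sqrt mN^2$, which is about $T^{1/20}$. This leads to our main result, in which $\|u\|_{H^s}=\infty$ if $u\notin H^s$.

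\begin{thm}[Polynomial growth]\label{th:2}\leavevmode
\begin{itemize}
\item[(i)] For a dense set of data in $X^\infty$, and hence in $X$, the solution to \eqref{eq:ms} satisfies
\begin{equation}\label{eq:growth}
\lim_{t\to+\infty}t^{-\theta}\|u(t)\|_{H^s}=\infty\qquad\text{for all }s>\frac74,\quad\theta<\frac{4s-7}{20}.
\end{equation}
\item[(ii)] The set of data for which \eqref{eq:growth} holds with $\limsup$ in place of $\lim$ contains a dense $G_\delta$ subset of $X$, and a dense $G_\delta$ subset of $X^\infty$.
\end{itemize}
\end{thm}

\begin{rem}
Thus the polynomial bounds of \cite{AMS} cannot be replaced by subpolynomial ones. Moreover, scattering in $H^2$ fails generically in every ball of $X$, and so does any modified scattering with an asymptotic dynamics bounded in $H^2$.
\end{rem}

\begin{rem}
We do not claim that the exponent is optimal, and the range $1<s\le7/4$ remains open. Our data are spread over large regions of space, so the theorems say nothing about data in weighted spaces.
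\end{rem}

The mechanism is inverse Cherenkov acceleration, which is known in accelerator physics \cite{FP}. Schr\"odinger waves can travel faster than light, and then they can stay in phase with a free electromagnetic wave. We construct a free wave of small energy that traps a wave packet in a harmonic well and pushes it forward. An adiabatic iteration, in the spirit of \cite{Nen}, turns this picture into a very accurate approximate solution.

The main difficulty is stability. A packet that is heavy enough to matter in $H^2$ has a self-field that is not perturbative on the time interval we need. We choose the incoming radiation, by a fixed point argument, so that the leading linearized self-interaction becomes half retarded and half advanced, as in the electrodynamics of Wheeler and Feynman \cite{WF}. The interaction is then symmetric. The only term that can still cause growth is nonresonant, and we remove it by a normal form built from the heat semigroup of the well. The passage from finite growth to generic growth uses Baire's theorem, as in \cite{Hani,GG}.

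One motivation for \eqref{eq:ms} is the Quantum Magneto-Hydrodynamic (QMHD) system, which follows from it by the Madelung transform \cite{Haas,ADM,AMS2}. In that language, our solutions are flows of constant energy in which part of the fluid reaches speeds of order $t^{1/5-o(1)}$.

Section \ref{sect:prel} fixes the notation, introduces a moving frame and collects some linear estimates. Theorem \ref{th:1} is proved in Section \ref{sect:acc}, and Theorem \ref{th:2} in Section \ref{sect:large}. Section \ref{sect:QMHD} gives the application to QMHD. Three lemmas from the stability argument are proved in the Appendix.

\section{Notation and Preliminaries}\label{sect:prel}
We write $x=(x_\perp,x_3)$ and $e_3=(0,0,1)$. We fix an even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$, all of whose positive powers are smooth. We set $(f,g)=\int fg$ and $\langle f,g\rangle=(f,\bar g)$.

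The construction depends on $\eps$, on a large integer $n$ and on $N$, chosen in this order. Constants in $\lesssim$ are independent of $N$ and $t$. We write $a\lap b$ if $a\le C(\log N)^Cb$. The symbol $N^{O(1)}$ stands for a power of $N$ whose exponent is an absolute constant, \emph{independent of $n$}.

We use the following result, which is \cite[Theorem 1.1]{AMS} for $\lambda=1$, up to a normalization of the constants. For $\lambda=0$ see \cite{NW}. The boundedness of the flow is the a priori estimate by which these papers continue local solutions.

\begin{proposition}\label{prop:gwp}
Every datum in $X$ generates a unique solution to \eqref{eq:ms} with $(u,A,\d_tA)\in C([0,\infty);X)$. Charge and energy are conserved. For every $T$, the flow map $X\to C([0,T];X)$ is continuous, and it is bounded on bounded sets.
\end{proposition}

\begin{lemma}\label{lem:weak}
If $\dd_j\rightharpoonup\dd$ weakly in $X$, then the corresponding solutions $(u_j,A_j)$ converge to $(u,A)$ in $C([0,T];H^1_{loc})$ for every $T$.
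\end{lemma}
\begin{proof}
The solutions are bounded in $C([0,T];X)$, so $(\d_tu_j,\d_t^2A_j)$ is bounded in $L^\infty_t(L^2\times H^{-1/2})$. Every subsequence therefore has a further subsequence that converges in $C([0,T];H^1_{loc})$. The densities $\rho_j,J_j$ are bounded in $L^1\cap L^2$ and converge locally, so $\phi_j$ and $\mathbb PJ_j$ converge weakly. The limit belongs to $L^\infty_tX$ and solves \eqref{eq:ms} with datum $\dd$. Such a solution is unique by the difference estimate in $L^\infty_tL^2_x\times L^4_{t,x}$ from the proof of \cite[Proposition 3.1]{ADM}, which uses only bounds in $L^\infty_tX$.
\end{proof}

Let $G_0(t)=\sin(t|D|)/|D|$ and $G=\mathbb PG_0$. Then
\begin{equation}\label{eq:G}
\|G(t)\|_{L^2\to L^2}\le|t|,\qquad\|\nabla G(t)\|_{L^2\to L^2}\le1,\qquad\|G(t)f\|_{L^2}+\|\d_tG(t)f\|_{H^{-1}}\lesssim\|f\|_{L^{6/5}}.
\end{equation}
By Kirchhoff's formula and the mean value property, the kernel of $G(t)$ equals $t\nabla^2(4\pi|x|)^{-1}$ in the region $|x|>|t|$.

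With $m$ and $T$ as in Theorem \ref{th:1}, we set
\[
\ell=N^{1+4\eps},\quad L=N^{1+5\eps},\quad\beta=L\ell^{-4}=N^{-3-11\eps},\quad v_0=N^{3\eps},\quad v(t)=(v_0^2+2\beta t)^{1/2},\quad Z(t)=\int_0^tv.
\]
Thus $v(T)=N$. The packet will have width $\ell$ and center $Z(t)e_3$, and the well will have width $L$. We write $v'=v(t')$, and similarly for other quantities. Since $dZ/dv=v^2/\beta$ and $dt/dv=v/\beta$,
\begin{equation}\label{eq:sep}
|Z(t)-Z(t')|\ge\tfrac23\max(v,v')|t-t'|.
\end{equation}
On the interval $I=\{t:v_0/2\le v(t)\le2N\}\supset[0,T]$ we define
\[
\omega=\ell^{-2}v^{-1},\qquad\varrho=m\ell^{-3}v^{-1/2},\qquad\delta=N^{2\eps}v^{-1},\qquad\mu=m\ell N^{3/2}=N^{-1-6\eps}.
\]
Here $\omega$ is the size of the spectral gap of the well and $\varrho$ is the density of the packet. Relative to the gap, $\mu$ measures the self-interaction and $\delta$ bounds all perturbations. On $I$ we have
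\begin{equation}\label{eq:par}
\mu\le N^{-1}\lesssim\delta\lesssim N^{-\eps},\qquad\beta\lesssim N^{-3\eps}\omega,\qquad\dot v=\beta/v\lesssim\omega\delta,\qquad\varrho^{\gamma-1}\le\omega(mv)^{2/3}\lesssim\mu\omega.
\end{equation}
The value of $m$ is dictated by the estimate
\begin{equation}\label{eq:key}
\int_0^T\mu\omega\delta\,dt=\frac{\mu N^{2\eps}}{\beta\ell^2}\int_{v_0}^N\frac{dv}v\le N^{-\eps}\log N.
\end{equation}

We now introduce the moving coordinates
\[
z=x_3-Z(t),\qquad y=\Big(\frac{x_\perp}\ell,\frac z{\ell\sqrt v}\Big),\qquad p=-i\nabla_x=-i\ell^{-1}(\nabla_{y_\perp},v^{-1/2}\d_{y_3}),
\]
and the unitary map $(\V_t\psi)(x)=(\varrho/m)^{1/2}\psi(y)$. Given a real function $\Lambda(t)$, we write
\begin{equation}\label{eq:frame}
u=\sqrt m\,e^{i(vz+\Theta(t))}\V_t\psi,\qquad\dot\Theta=\tfrac12v^2-\omega(v+2^{-1/2})-\Lambda.
\end{equation}
Then $\rho=\varrho|\psi|^2$ and $J=\varrho\RE(\bar\psi(ve_3+p-A)\psi)$. The Schr\"odinger equation becomes
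\begin{equation}\label{eq:psi}
i\d_t\psi=(H+\N[\psi,A]-\Lambda)\psi,
\end{equation}
where
\begin{gather*}
H=\omega(vh_\perp+h_3),\qquad h_\perp=\tfrac12(-\Delta_{y_\perp}+|y_\perp|^2)-1,\qquad h_3=-\tfrac12\d_{y_3}^2+y_3^2-2^{-1/2},\\
\N[\psi,A]=U-vA_3-A\cdot p+\tfrac12|A|^2+\frac{i\dot v}{2v}\big(y_3\d_{y_3}+\tfrac12\big)+(-\Delta_x)^{-1}(\varrho|\psi|^2)+\lambda\varrho^{\gamma-1}|\psi|^{2\gamma-2},\\
U=\dot vz-\ell^{-4}\big(\tfrac12|x_\perp|^2+z^2/v^2\big).
\end{gather*}
The operator $\N[\psi,A]$ is symmetric. The kernel of $H$ is spanned by the normalized Gaussian $\psi_0=c_*\exp(-|y_\perp|^2/2-y_3^2/\sqrt2)$, and $H\ge\omega$ on its orthogonal complement.

The \emph{tube} is the set $\T=\{t\in I,\ |y|\le3\log N\}$. At a fixed time, $\|\cdot\|$ denotes the norm of $L^2(dy)$, and $\|\cdot\|_\T$ the same norm restricted to the tube. We put $\chi_N=\chi(|y|/\log N)$. Note that $(1-\chi_N)\psi_0=O(N^{-\infty})$ in the Schwartz topology.

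For a positive function $M(t)$, we write $f\in\S(M)$ if for all $j,\alpha$ there is $C$ such that
\[
|\d_t^j\d_y^\alpha f(t,y)|\le CM(t)\beta^j(\langle y\rangle\log N)^C,\qquad t\in I.
\]
The time derivatives are taken at fixed $y$. For electromagnetic potentials this is required only on $\T$. Every power $v^a$ belongs to $\S(v^a)$.

Let $\Pi_0$ be the orthogonal projection onto $\psi_0$, and set
\[
\mathcal P_\sigma(t)=e^{-\sigma H(t)}-\Pi_0,\qquad\mathcal L=\psi_0^{-1}(vh_\perp+h_3)\psi_0,\qquad[f]=\int f\psi_0^2\,dy.
\]

\begin{lemma}\label{lem:osc}
If $f\in\S(M)$ and $[f]=0$, then the solution of $\mathcal Lg=f$, $[g]=0$, belongs to $\S(M)$. Furthermore, for fixed $q,R>0$ and $|\alpha|\le1$,
\begin{equation}\label{eq:heat}
\|\psi_0^q\,\mathcal P_\sigma\,\d_y^\alpha\,e^{R|y|}\|_{L^2\to L^2}\lesssim(\sigma\omega)^{-1/2}e^{-\sigma\omega/2},\qquad\sigma>0.
\end{equation}
\end{lemma}
\begin{proof}
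We have $\mathcal L=v\mathcal L_\perp+\mathcal L_3$, with the Ornstein--Uhlenbeck operators $\mathcal L_\perp=-\frac12\Delta_{y_\perp}+y_\perp\cdot\nabla_{y_\perp}$ and $\mathcal L_3=-\frac12\d_{y_3}^2+\sqrt2y_3\d_{y_3}$. By Mehler's formula, $e^{-s\mathcal L}$ preserves polynomial bounds on a function and its derivatives, and it gains a factor $e^{-s}$ on functions of mean zero. This is uniform in $v\ge1$. A time derivative of the semigroup produces the factor $-s\dot v\mathcal L_\perp$. Hence $g=\int_0^\infty e^{-s\mathcal L}f\,ds\in\S(M)$.

Let $h$ be $h_\perp$ or $h_3$, let $\Pi$ be its ground state projection, and work in $L^2$ with the weight $e^{-R|\cdot|}$ in the corresponding variables. For $s\le1$, Mehler's kernel and its gradient satisfy the usual Gaussian bounds, so $e^{-sh}\d^\alpha$ has norm $O(s^{-|\alpha|/2})$. For $s\ge1$ write
\[
e^{-sh}-\Pi=e^{-h/2}(e^{-(s-1)h}-\Pi)e^{-h/2}.
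\]
The kernel of $e^{-h/2}$ has Gaussian decay in both variables, so $(e^{-sh}-\Pi)\d^\alpha$ has norm $O(e^{-s})$. Now \eqref{eq:heat} follows from the identity $\mathcal P_\sigma=(e^{-svh_\perp}-\Pi_\perp)e^{-sh_3}+\Pi_\perp(e^{-sh_3}-\Pi_3)$, where $s=\sigma\omega$.
\end{proof}

The packet outruns its own light cones, so its self-interaction is essentially confined to time differences of order $\tau_0(t)=\ell v^{-1/2}(\log N)^2$. We introduce the symmetric cutoff
\[
\kappa(t,t')=\chi\Big(\frac{t-t'}{\tau_0((t+t')/2)}\Big).
\]
Since $\beta\tau_0\ll1$, we have $v'\sim v$ and $|t-t'|\le3\tau_0(t)$ on the support of $\kappa$. On the support of $1-\kappa$ we have $|t-t'|\ge\tau_0(t)/2$.

\begin{lemma}[Self-field]\label{lem:self}
Let $f$ be supported in $\T$, and let $\mathsf j=\varrho vf$. For $t\in I$,
\begin{gather}
v\int_I\kappa\,\|G(t-t')\mathsf j(t')\|\,dt'\lap\mu\omega\sup_{|t'-t|\le3\tau_0}\|f(t')\|,\label{eq:near}\\
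v\int_I(1-\kappa)\|G(t-t')\mathsf j(t')\|_\T\,dt'+\|(-\Delta_x)^{-1}(\varrho f)(t)\|_\T\lap N^{-1}\mu\omega\sup_I\|f\|.\label{eq:far}
\end{gather}
If $f\in\S(1)$, then $(-\Delta_x)^{-1}(\varrho f)\in\S(\mu\omega)$. If in addition $f$ vanishes near the endpoints of $I$, then $v\int_{t'<t}G(t-t')\mathsf j(t')\,dt'\in\S(\mu\omega)$.
\end{lemma}
\begin{proof}
The first bound in \eqref{eq:G} gives \eqref{eq:near}, because $\varrho v^2\tau_0^2\lap m\sqrt v/\ell\lesssim\mu\omega$.

Suppose that $(t,x),(t',x')\in\T$ and $|t-t'|\ge\tau_0/2$. The sections of the tube have length $6\ell\sqrt v\log N$, so \eqref{eq:sep} gives $|x-x'|\gtrsim\max(v,v')|t-t'|$. The kernel of $G(t-t')$ is therefore $O(\max(v,v')^{-3}|t-t'|^{-2})$. Since $\|\mathsf j(t')\|_{L^1_x}\lap mv'\|f(t')\|$, the first term in \eqref{eq:far} is $\lap m(v\tau_0)^{-1}\sup\|f\|$. The integral of $|x-x'|^{-1}$ over a section of the tube is $\lap\ell^2$, so Schur's test bounds the second term by $\varrho\ell^2\|f\|$, up to logarithms. Both factors are $\lap m/(\ell\sqrt v)\lesssim N^{-1}\mu\omega$.

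For the last assertions, put $t'=t-\tau$ and differentiate at fixed $\tau$. In the part containing $\kappa$, use
\[
\d_t|_y=\mathsf D+\frac{\dot v}{2v}y_3\d_{y_3},\qquad\mathsf D=\d_t|_x+v(t)\d_{x_3}.
\]
The operators $\d_y$ and $\mathsf D$ commute with $G(\tau)$. Acting on $\kappa\,\mathsf j(t-\tau)$, they produce factors $\lap1$ and $\lap\beta$ respectively, because $(v-v')\d_{x_3}=O(\beta\tau/\ell)\d_{y_3}$. We conclude by \eqref{eq:near} and the Sobolev embedding in $y$. In the part containing $1-\kappa$, and in the Coulomb potential, we differentiate the kernels at fixed $y,y'$, using $|\d_t^j(x-x')|\lesssim\beta^j|x-x'|$. Spatial derivatives are moved onto $f$.
\end{proof}

\section{Acceleration of a wave packet}\label{sect:acc}
The proof of Theorem \ref{th:1} has three parts. Lemma \ref{lem:wave} constructs the accelerating wave, Proposition \ref{prop:app} an approximate solution, and Proposition \ref{prop:exact} an exact solution. We set
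\[
\eta=N^{-n}.
\]

\begin{lemma}\label{lem:wave}
There are smooth divergence free solutions $A^{tr},A^{re}$ of $\Box A=0$ such that
\begin{itemize}
\item[(a)] $vA^{tr}_3-U\in\S(\omega\delta)$ and $A^{tr}\in\S(N^{2\eps}\omega)$;
\item[(b)] $A^{re}$ and each of its spatial derivatives are $O(\eta^4)$ on $\T\cap\{0\le t\le T\}$;
\item[(c)] the data of $A^{tr}+A^{re}$ at $t=0$ are $O(N^{-\eps/2})$ in $H^k\times H^k$ for every $k$.
\end{itemize}
\end{lemma}

The wave $A^{tr}$ is the trap. The reflected wave $A^{re}$ serves only to make the initial potential small in $L^2$.

\begin{proof}
Let $\xi=x_\perp/L$, $\zeta=z/(Lv)$ and $\Box'=\d_\zeta^2-\Delta_\xi$. Then
\[
U=\beta L\,U_*,\qquad U_*=\zeta-\tfrac12|\xi|^2-\zeta^2,\qquad\Box'U_*=0 .
\]
Fix a large integer $l$. Let $\Psi_*$ solve $\Box'\Psi_*=0$ with $C_c^\infty$ data at $\zeta=0$. We choose these data to be polynomials on $|\xi|\le2$, in such a way that $\Delta_\xi^{l+1}\Psi_*$ and $U_*$ have the same Cauchy data there. Then $\Delta_\xi^{l+1}\Psi_*=U_*$ for $|\xi|+|\zeta|\le2$.

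Let $\chi_-(\zeta)$ be smooth, equal to $1$ for $\zeta\le-1$ and to $0$ for $\zeta\ge1$. Then $q_*=\Box'(\chi_-\Psi_*)$ belongs to $C_c^\infty(\R^3)$. The advanced and retarded solutions with source $q_*$ are $\chi_-\Psi_*$ and $(\chi_--1)\Psi_*$. Subtracting them and using the method of descent, we get
\begin{equation}\label{eq:descent}
\Psi_*(\xi,\zeta)=\int_{\R^3}\frac{q_*(\xi-h_\perp,\zeta+|h|)-q_*(\xi-h_\perp,\zeta-|h|)}{4\pi|h|}\,dh,
\end{equation}
where, in this proof, $h=(h_\perp,h_3)$ is a variable in $\R^3$.

Let $\chi_0(t)$ be supported in $\{v_0/4\le v\le4N\}$ and equal to $1$ on $\{v_0/3\le v\le3N\}$, with $\d_t^j\chi_0=O(\beta^j)$. Put $t_1=L^{9/8}$ and $\chi_2(t)=1-\chi(t/t_1)$, and define
\[
q=\chi_0(t)\frac\beta{Lv}\,q_*(\xi,\zeta),\qquad\mathcal D=L^2(L^2\Delta_{x_\perp})^l(-\nabla_{x_\perp}\d_{x_3},\Delta_{x_\perp}),
\]
\[
A^{tr}(t)=\mathcal D\int G_0(t-t')q(t')\,dt',\qquad A^{re}(t)=\mathcal D\int G_0(t+t')\chi_2(t')q(t')\,dt'.
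\]
These are divergence free solutions of the wave equation.

(a) By Kirchhoff's formula, $A^{tr}=\mathcal D\Psi$ with
\[
\Psi(t,x)=L^2\int_{\R^3}\frac{q(t-L|h|,x-Lh)-q(t+L|h|,x-Lh)}{4\pi|h|}\,dh.
\]
Let $t\in I$ and $|\xi|+|\zeta|\le1$. This region contains $\T$. By \eqref{eq:sep}, $|h|\lesssim1$ on the support of the integrand. The last argument of $q_*$ is then $\zeta\pm|h|-h_3/v+O(\beta L/v^2)$, and $v(t\mp L|h|)=v(1+O(\beta L/v^2))$. We expand in $h_3/v$. The linear term is odd in $h_3$ and integrates to zero. Since $\beta L\le1$, formula \eqref{eq:descent} gives
\[
\Psi=\frac{\beta L}v\big(\Psi_*+O(v^{-2})\big).
\]
The remainder obeys the same bound after differentiation in $\xi,\zeta$, and each time derivative at fixed $\xi,\zeta$ gains a factor $\beta$. Therefore $vA^{tr}_3-U$ and $A^{tr}_\perp$ belong to $\S(\beta L/v^2)$. As $\beta L/v=N^{2\eps}\omega$, this proves (a).

(b) We have
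\[
A^{re}(t,x)=\mathcal D\sum_\pm\pm\int\frac{(\chi_2q)(-t\pm|x-x'|,x')}{4\pi|x-x'|}\,dx'.
\]
Let $(t,x)\in\T$ with $t\ge0$, and let $t'=-t\pm|x-x'|$. On the support of the integrand, $|x_\perp-x'_\perp|\lesssim L$ and $|x-x'|\ge t_1$. Indeed, if $t'\ge t_1$ then $|x-x'|=t+t'$, and if $t'\le-t_1$ we use \eqref{eq:sep}.

Each derivative of the integrand with respect to $|x-x'|$ costs $O(1/L)$. Each derivative with respect to $s=|x_\perp-x_\perp'|^2$ thus costs $O(1/(Lt_1))$. Since $\Delta_{x_\perp}=4(s\d_s^2+\d_s)$, the operator $(L^2\Delta_{x_\perp})^l$ gains $(L/t_1)^l=L^{-l/8}$. Hence $A^{re}$ and its derivatives are $\lesssim N^{O(1)}L^{-l/8}$, and it suffices to take $l$ large.

(c) The field $\mathsf j=\mathcal Dq$ satisfies $\|\mathsf j(t)\|_{H^k}^2\lesssim\beta^2L/v$. The initial potential is $\int(\chi_2-1)G_0(t')\mathsf j\,dt'$, whose $H^k$ norm is $\lesssim t_1^2\beta L^{1/2}\le N^{-1/5}$. The initial time derivative is $\int\cos(t'|D|)\tilde{\mathsf j}\,dt'$, with $\tilde{\mathsf j}=(1+\chi_2)\mathsf j$. Adding the squared norm of the corresponding sine integral, we bound its squared $H^k$ norm by
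\[
\iint\big\langle\cos((t'-t'')|D|)\tilde{\mathsf j}(t'),\tilde{\mathsf j}(t'')\big\rangle_{H^k}\,dt'dt''.
\]
By finite speed of propagation and \eqref{eq:sep}, the integrand vanishes unless $|t'-t''|\lesssim L$. The integral is therefore
\[
\lesssim\beta^2L^2\int_{\operatorname{supp}\chi_0}\frac{dt}v\lesssim\beta L^2N=N^{-\eps}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:app}
There exist a real function $\Lambda(t)\in\S(\omega\delta)$, a function $\psi^a=\chi_N\psi_0(1+\tilde g)$ with $\tilde g\in\S(\delta)$, and a divergence free field $A^a$ with the following properties on $[0,T]$. Define $u^a$ from $\psi^a$ by \eqref{eq:frame}, and let $\N^a=\N[\psi^a,A^a]$.
\begin{itemize}
\item[(a)] We have $\|\psi^a\|=1+O(N^{-\infty})$ and
\[
i\d_t\psi^a=(H+\N^a-\Lambda)\psi^a+r,\qquad\Box A^a=\mathbb P(J(u^a,A^a)+r').
\]
The errors $r,r'$ are supported in $\T$, and they are $O(\eta^3)$ together with each spatial derivative.
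\item[(b)] On $\T$ we have $|A^a|\lap N^{2\eps}\omega$. Moreover $(\N^a-\Lambda)w=c_0w+\diver_y(c_1w)$, where the coefficients are $\lap\omega\delta$ on $\T$ and at most $N^{O(1)}\langle y\rangle^2$ everywhere.
\item[(c)] For every $k$, the $H^k\times H^k$ norm of $(A^a,\d_tA^a)$ is $O(N^{-\eps/2})$ at $t=0$, and is $\lesssim N^{O(1)}$ on $[0,T]$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\chi_1(t)\in\S(1)$ equal $1$ on $[0,T]$ and vanish near the endpoints of $I$. We start from $g_0=0$ and $A^s_0=0$. Given $g_j$, with $[g_j]=0$, and $A^s_j$, we put
\begin{gather*}
\mathsf c_j=(1-[|g_j|^2])^{1/2},\qquad\psi^{(j)}=\chi_N\psi_0(\mathsf c_j+g_j),\qquad A^{(j)}=A^{tr}+A_j^s,\\
F_j=\psi_0^{-1}\N[\psi^{(j)},A^{(j)}]\psi^{(j)},\qquad\Lambda_j=([F_j]-i\dot{\mathsf c}_j)/\mathsf c_j .
\end{gather*}
Let $J^{(j)}$ be the current of $(\psi^{(j)},A^{(j)})$. The next iterates are
\[
g_{j+1}=\omega^{-1}\mathcal L^{-1}\big(i\d_tg_j+\Lambda_jg_j-F_j+[F_j]\big),\qquad A^s_{j+1}(t)=\int_{t'<t}G(t-t')(\chi_1J^{(j)})(t')\,dt'.
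\]
The power term causes no loss of smoothness, since $|\psi^{(j)}|^{2\gamma-2}=(\chi_N\psi_0)^{2\gamma-2}|\mathsf c_j+g_j|^{2\gamma-2}$ and $\mathsf c_j+g_j$ is close to $1$ on $\T$.

By \eqref{eq:par} and Lemmas \ref{lem:osc}, \ref{lem:self} and \ref{lem:wave}(a), we obtain inductively
\[
g_j\in\S(\delta),\qquad vA^s_j\in\S(\mu\omega),\qquad F_j,\Lambda_j\in\S(\omega\delta).
\]
All coefficients of $\N[\psi^{(j)},A^{(j)}]$ belong to $\S(\omega\delta)$ on $\T$. For the term $A\cdot p$ this uses $N^{2\eps}/\ell\le\delta$. We claim next that
\begin{equation}\label{eq:iter}
g_{j+1}-g_j\in\S(N^{-j\eps}),\qquad v(A^s_{j+1}-A^s_j)\in\S(N^{-(j+1)\eps}\omega).
\end{equation}
This holds for $j=0$. If it holds for some $j$, then $F_{j+1}-F_j$, $\Lambda_{j+1}-\Lambda_j$ and $\d_t(g_{j+1}-g_j)$ belong to $\S(N^{-(j+1)\eps}\omega)$, because $\delta+\beta/\omega\lesssim N^{-\eps}$. Also $J^{(j+1)}-J^{(j)}\in\S(N^{-j\eps}\varrho v)$. Lemmas \ref{lem:osc} and \ref{lem:self}, together with $\mu\le N^{-2\eps}$, give \eqref{eq:iter} for $j+1$.

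By construction,
\[
\psi_0^{-1}(i\d_t-H+\Lambda_j)\big(\psi_0(\mathsf c_j+g_j)\big)-F_j=\omega\mathcal L(g_{j+1}-g_j).
\]
Inserting $\chi_N$ produces an error $O(N^{-\infty})$. For $j$ large, $\psi^{(j)}$ therefore solves \eqref{eq:psi}, with $\Lambda_j$ and $A^{(j)}$, up to $O(\eta^4)$. Pair this equation with $\psi^{(j)}$. Since $H+\N$ is symmetric and $\frac d{dt}\|\psi^{(j)}\|^2=O(N^{-\infty})$, we get $\IM\Lambda_j=O(\eta^4)$. Hence (a) and (b) hold with
\[
\psi^a=\psi^{(j)},\qquad\Lambda=\RE\Lambda_j,\qquad A^a=A^{tr}+A^{re}+A^s_j .
\]

Finally, $\|J^{(j-1)}\|_{L^{6/5}\cap H^k}\lap mv$, and the negative part of $I$ has length at most $v_0^2/\beta$. By \eqref{eq:G}, the data of $A_j^s$ at $t=0$ are $\lap mv_0^3/\beta=N^{-1/2+10\eps}$, and its norm on $[0,T]$ is $\lap mNT$. Together with Lemma \ref{lem:wave}(c), this gives (c), and also the global bound in (b).
\end{proof}

\begin{proposition}\label{prop:exact}
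If $n$ is large, there exist a solution $(u,A)$ to \eqref{eq:ms} with data in $X^\infty$ and a real function $\vartheta(t)$ such that $u(0)=u^a(0)$,
\[
\|(A-A^a,\d_tA-\d_tA^a)(0)\|_{H^k\times H^k}\lesssim N^{k+O(1)}\eta\quad\text{for every }k,
\]
\[
\|e^{-i\vartheta}u-u^a\|_{H^1}+\|A-A^a\|_{H^1}\le N^{O(1)}\eta^{1/2}\quad\text{on }[0,T].
\]
\end{proposition}

We first select the solution. For divergence free $(b_0,b_1)\in H^{3/2}\times H^{1/2}$, let $(u,A)$ be the solution with datum $(u^a(0),A^a(0)+b_0,\d_tA^a(0)+b_1)$. Define $\psi$ by \eqref{eq:frame}, and let
\[
D(t)=\min_{\vartheta\in\R}\|e^{-i\vartheta}\psi(t)-\psi^a(t)\|,\qquad\Xi(t)=\chi\Big(\eta^{-1}\max_{[0,t]}D\Big).
\]
Where $\Xi\ne0$, the number $\alpha=\langle\psi,\psi^a\rangle$ has modulus close to $1$, and the minimum is attained at $e^{i\vartheta}=\alpha/|\alpha|$. There we put
\[
w=e^{-i\vartheta}\psi-\psi^a,\qquad\mathsf j_w=2\varrho v\,\Xi\,\chi_N\psi_0\,(\RE w)\,e_3 .
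\]
Elsewhere $\mathsf j_w=0$. This is the leading part of the linearized current. Let $\mathsf M$ be convolution in $x$ with a standard mollifier at scale $1/N$, and consider the free wave
\begin{equation}\label{eq:b}
b(t)=-\frac12\int_0^TG(t-t')\,\mathsf M\mathsf j_w(t')\,dt'.
\end{equation}

By Proposition \ref{prop:gwp}, the map $(b_0,b_1)\mapsto(b,\d_tb)(0)$ is continuous. Its range is relatively compact. Indeed $\|\Xi w\|\le2\eta$, so before $\mathbb P$ is applied the data of \eqref{eq:b} are supported in a fixed ball and bounded in every $H^k$. Schauder's theorem gives a fixed point, and from now on $(u,A)$ is the corresponding solution. Note that
\begin{equation}\label{eq:bsmall}
\|(b,\d_tb)(t)\|_{H^k\times H^k}\lesssim N^{k+O(1)}\eta,\qquad0\le t\le T.
\end{equation}

Let $[0,t_*]\subset[0,T]$ be the maximal interval on which $D\le\eta$. There $\Xi=1$. We set
\[
a=A-A^a,\qquad\N=\N[\psi,A],\qquad\Gamma=(\N-\N^a)\psi^a,\qquad\nu=2\lambda(\gamma-1)\varrho^{\gamma-1}.
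\]
The next three lemmas hold on $[0,t_*]$ and are proved in the Appendix.

\begin{lemma}\label{lem:1}
We have $\|a\|_{L^2}\le N^{O(1)}\eta$ and $\|w\|_{H^1}+\|a\|_{H^1}\le N^{O(1)}\eta^{1/2}$.
\end{lemma}

\begin{lemma}\label{lem:2}
There are real bounded operators $K(t,t')$ on $L^2(dy)$, vanishing where $\kappa(t,t')=0$, such that $K(t,t')^*=K(t',t)$,
\begin{equation}\label{eq:K}
\int_0^T\|K(t,t')\|\,dt'\lap\mu\omega,\qquad\int_0^T\|(\d_t+\d_{t'})K(t,t')\|\,dt'\lap\mu\omega^2\delta,
\end{equation}
and
\begin{equation}\label{eq:Gamma}
\Big\|\Gamma+\psi_0\int_0^TK(t,t')(\Xi\psi_0\RE w)(t')\,dt'-\nu\psi_0^{2\gamma-2}\RE w\Big\|\lap\mu\omega\delta\eta .
\end{equation}
Moreover,
\begin{equation}\label{eq:mod}
\|\Gamma\|+|\dot\vartheta|\lap\mu\omega\eta,\qquad\frac d{dt}|\alpha|=\IM\langle w,\Gamma\rangle+O(\eta^{5/2}).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:3}
The complex bilinear expressions
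\[
I_1=\int_0^{t_*}\!\!\int_0^{t_*}\big(\psi_0w(t),K(t,t')\psi_0w(t')\big)\,dt'dt,\qquad I_2=\int_0^{t_*}\nu\,\big(\psi_0^{\gamma-1}w,\psi_0^{\gamma-1}w\big)\,dt
\]
satisfy $|I_1|+|I_2|\lap N^{-\eps}\eta^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
We have $w(0)=0$ and $\|w\|^2=2-2|\alpha|+O(N^{-\infty})$. By \eqref{eq:mod},
\[
\|w(t_*)\|^2=-2\int_0^{t_*}\IM\langle w,\Gamma\rangle\,dt+O(T\eta^{5/2}).
\]
We insert \eqref{eq:Gamma}. By \eqref{eq:key}, the remainder contributes $\lap N^{-\eps}\eta^2$. The times $t'>t_*$ matter only when $t_*-t\lesssim\tau_0$, so they contribute $\lap\tau_0\mu\omega\eta^2\le\mu\eta^2$. On the square $[0,t_*]^2$, the symmetry of $K$ gives
\[
2\iint\big(\psi_0\IM w(t),K(t,t')\psi_0\RE w(t')\big)\,dt'dt=\IM I_1 .
\]
The term containing $\nu$ gives $-\IM I_2$. Lemma \ref{lem:3} now yields $D(t_*)^2\lap N^{-\eps}\eta^2$. For $N$ large this implies $D(t_*)<\eta$, so $t_*=T$. The conclusions follow from \eqref{eq:bsmall} and Lemma \ref{lem:1}.
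\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
Take the solution of Proposition \ref{prop:exact}, with $n$ large in terms of $k$. We have $\|u(0)\|_{H^k}\lap\sqrt m\,v_0^k\le N^{-1/4}$, and the Maxwell data are $O(N^{-\eps/2})$ in $H^k\times H^k$. The charge is $m(1+o(1))$. The approximate solution satisfies $\int J_3\,dx=mv(1+o(1))$, and the exact value differs from this by at most $N^{O(1)}\eta^{1/2}$. Finally, $v\ge N/\sqrt2$ on $[T/2,T]$.
\end{proof}

\begin{rem}
The lack of Strichartz estimates for \eqref{eq:ms} was pointed out in \cite{ADM}. Globally in time they are false, even for small smooth solutions. The solution above keeps half of its charge in a set of volume $\lap\ell^3\sqrt N$ for all $t\in[0,T]$. If $\frac2q+\frac3r=\frac32$ and $2\le q<\infty$, H\"older's inequality gives $T\ell^{-2}N^{-1/3}\|u_0\|_{L^2}^q\lap\|u\|_{L^q_tL^r_x}^q$, and $T\ell^{-2}N^{-1/3}\gtrsim N^{8/3}$.
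\end{rem}

\section{Growth for large times}\label{sect:large}
We now prove Theorem \ref{th:2} by placing the data of Theorem \ref{th:1} far away from a given datum.

Let $T_j=2^j$. For fixed $\eps$, Theorem \ref{th:1} applies to every sufficiently large value of $T$. Letting $\eps_j\to0$ slowly enough, we obtain for large $j$ parameters $N_j,m_j$ and data $\dd_j\in X^\infty$, with final time $T_j$, such that
\begin{equation}\label{eq:seq}
N_j=T_j^{1/5-o(1)},\qquad m_j=N_j^{-7/2-o(1)},\qquad\sum_j\|\dd_j\|_{X^k}<\infty\quad\text{for every }k.
\end{equation}
By a cutoff we mean here a function $\varphi=\chi(|x-x_0|/R)$ with $R\ge1$. Let $\mathcal B_j(\varphi)$ be the set of data in $X$ whose solution satisfies
\begin{equation}\label{eq:beam}
\int\varphi^2\rho(t)\,dx<2m_j,\qquad\int\varphi^2J_3(t)\,dx>\frac14m_jN_j\qquad\text{for all }t\in[T_j/2,T_j].
\end{equation}
This set is open in $X$. By Lemma \ref{lem:weak}, any sequence converging weakly to a point of $\mathcal B_j(\varphi)$ eventually lies in it. By Theorem \ref{th:1}, $\dd_j\in\mathcal B_j(\varphi)$ if $R$ is large. We put $\mathcal B_j=\bigcup_\varphi\mathcal B_j(\varphi)$, which is open and translation invariant.

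\begin{lemma}\label{lem:beam}
Suppose that \eqref{eq:beam} holds, possibly with non-strict inequalities. Then for $s\ge1$ we have $\|u(t)\|_{H^s}\ge c\sqrt{m_j}N_j^s$ on $[T_j/2,T_j]$, where $c>0$ depends only on $s$ and on the energy.
\end{lemma}
\begin{proof}
Let $f=\varphi u(t)$. Then
\[
\tfrac14m_jN_j\le\langle(-i\d_{x_3}-A_3)f,f\rangle\le\|f\|_{H^{1/2}}^2+\|A\|_{L^6}\|f\|_{L^{12/5}}^2\lesssim\|f\|_{L^2}^{2-1/s}\|f\|_{H^s}^{1/s}.
\]
It remains to use $\|f\|_{L^2}^2\le2m_j$ and $\|f\|_{H^s}\lesssim\|u\|_{H^s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $\mathsf T_x$ denote translation by $x$. For any $\dd\in X$, as $|x|\to\infty$,
\[
\dd+\mathsf T_x\dd_j\rightharpoonup\dd,\qquad\mathsf T_{-x}(\dd+\mathsf T_x\dd_j)\rightharpoonup\dd_j .
\]
Hence $\dd+\mathsf T_x\dd_j\in\mathcal B_j$ for $|x|$ large. Moreover, if $\dd$ lies in finitely many given sets $\mathcal B_i(\varphi_i)$, so does $\dd+\mathsf T_x\dd_j$ for $|x|$ large.

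To prove (i), fix $\dd\in X^\infty$ and a large $j_0$. We choose $x_j$ and $\varphi_j$ inductively, so that
\[
\dd+\sum_{i=j_0}^j\mathsf T_{x_i}\dd_i\in\bigcap_{i=j_0}^j\mathcal B_i(\varphi_i)\qquad\text{for every }j\ge j_0 .
\]
By \eqref{eq:seq}, these data converge in $X^\infty$, and the limit tends to $\dd$ as $j_0\to\infty$. By continuity of the flow, the limit satisfies \eqref{eq:beam} with non-strict inequalities for every $j\ge j_0$. The intervals $[T_j/2,T_j]$ cover a half-line, and $\sqrt{m_j}N_j^s=T_j^{(4s-7)/20-o(1)}$. Lemma \ref{lem:beam} gives \eqref{eq:growth}.

For (ii), observe that each open set $\bigcup_{j\ge j_0}\mathcal B_j$ is dense in $X$, and its intersection with $X^\infty$ is dense in $X^\infty$, because $\dd_j\to0$. By Baire's theorem, the intersection over $j_0$ is a dense $G_\delta$ set in either space. Its elements belong to infinitely many $\mathcal B_j$, and we apply Lemma \ref{lem:beam} again.
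\end{proof}

\section{Quantum Magnetohydrodynamics}\label{sect:QMHD}
The QMHD system couples the Maxwell equations, with charge $\rho$ and current $J$, to
\begin{equation}\label{eq:QMHD}
\left\{\begin{aligned}
&\d_t\rho+\diver J=0,\\
&\d_tJ+\diver\Big(\frac{J\otimes J}\rho\Big)+\nabla P(\rho)=\rho E+J\wedge B+\frac12\rho\nabla\Big(\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big),
\end{aligned}\right.
\end{equation}
where $P(\rho)=\frac{\gamma-1}\gamma\rho^\gamma$. Take $\lambda=1$. By \cite[Proposition 5.2]{ADM}, a solution to \eqref{eq:ms} with data in $X$ generates a finite energy weak solution to \eqref{eq:QMHD}, in the sense of \cite[Definition 5.1]{ADM}. The fields are $E=-\d_tA-\nabla\phi$ and $B=\nabla\wedge A$, and the energy is conserved.

Let $V=J/\rho$ be the fluid velocity, with $V=0$ where $\rho=0$. The energy bounds the second moment $\int\rho|V|^2$. Higher moments need not be bounded.

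\begin{proposition}
For the dense set of data constructed in Theorem \ref{th:2}(i), the solution to \eqref{eq:QMHD} satisfies, for every $\sigma>0$ and all large $t$,
\[
\int_{\{|V|\ge t^{1/5-\sigma}\}}|J(t)|\,dx\ge t^{-1/2-\sigma}.
\]
Furthermore, $t^{-\theta}\int\rho|V|^q\,dx\to\infty$ for all $q>7/2$ and $\theta<(2q-7)/10$. For the generic data of Theorem \ref{th:2}(ii), both statements hold along a sequence of times.
\end{proposition}
\begin{proof}
Let $t\in[T_j/2,T_j]$. By \eqref{eq:beam}, the set $\{|V|<N_j/16\}$ contributes at most $m_jN_j/8$ to $\int\varphi^2J_3$. Its complement therefore carries a current of at least $m_jN_j/8$. Jensen's inequality for the measure $\varphi^2\rho\,dx$ gives $\int\rho|V|^q\,dx\gtrsim m_jN_j^q$. We conclude by \eqref{eq:seq}.
\end{proof}

\section{Appendix - Stability estimates}
We prove Lemmas \ref{lem:1}, \ref{lem:2} and \ref{lem:3}. Suprema are taken over $[0,t_*]$. Passing between the variables $x$ and $y$ changes the norms used below by factors $N^{O(1)}$.

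\begin{proof}[Proof of Lemma \ref{lem:1}]
Let $W=e^{-i\vartheta}u-u^a$, so that $\|W\|_{L^2}\le\eta$. The conservation laws give $\|u\|_{H^1}+\|\nabla A\|_{L^2}\lesssim1$. Hence
\[
Y:=\sup\big(\|W\|_{H^1}+\|\nabla a\|_{L^2}\big)\le N^{O(1)}.
\]
The field $\RE(\bar u^apW)-\RE(\bar Wpu^a)$ is a gradient, so it is annihilated by $\mathbb P$. Therefore
\begin{equation}\label{eq:a}
a(t)=b(t)+\int_0^tG(t-t')\big(\mathsf j_1-|u^a|^2a+\mathsf j_2\big)(t')\,dt',
\end{equation}
where
\[
\mathsf j_1=2\RE(\bar W(p-A^a)u^a),\qquad\mathsf j_2=\RE(\bar W(p-A^a)W)-(|u|^2-|u^a|^2)a-r'.
\]
In the moving frame $\mathsf j_1=2\varrho\RE(\bar w(ve_3+p-A^a)\psi^a)$. By Proposition \ref{prop:app},
\begin{equation}\label{eq:j1}
\mathsf j_1=\mathsf j_w+\varrho vf_1,\qquad\operatorname{supp}f_1\subset\T,\qquad\|f_1\|\lap\delta\eta .
\end{equation}
Let $Q=\sup\|\mathsf j_2\|_{L^{6/5}}$. We use $\|\bar W\nabla W\|_{L^{6/5}}\le\|W\|_{L^3}\|\nabla W\|_{L^2}$ and
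\[
\|(|u|^2-|u^a|^2)a\|_{L^{6/5}}\le\|W\|_{L^2}(\|u\|_{L^6}+\|u^a\|_{L^6})\|a\|_{L^6}
\]
to get
\begin{equation}\label{eq:Q}
Q\le N^{O(1)}\big(\eta^{1/2}Y^{3/2}+\eta Y+\eta^2\big).
\end{equation}
In particular $Q\le1$.

Apply Lemma \ref{lem:self} to $b$, $\mathsf j_1$ and $|u^a|^2a$ in \eqref{eq:a}, and \eqref{eq:G} to $\mathsf j_2$. This gives
\begin{equation}\label{eq:atube}
v\|a(t)\|_\T\lap\mu\omega\big(\eta+\sup\|a\|_\T\big)+N^{O(1)}Q.
\end{equation}
Since $\mu\omega\le N^{-2}$, it follows that $\sup\|a\|_\T\le N^{-1}\eta+N^{O(1)}Q$. Returning to \eqref{eq:a}, and using \eqref{eq:G} and \eqref{eq:bsmall}, we obtain
\begin{equation}\label{eq:aL2}
\|a\|_{L^2}+\|\d_ta\|_{H^{-1}}\le N^{O(1)}(\eta+Q).
\end{equation}

To estimate $Y$ we use the energy. By Proposition \ref{prop:app}(a), $\mathcal E(u^a,A^a)$ varies by at most $N^{O(1)}\eta^3$ on $[0,T]$. Since $\mathcal E(u,A)$ is constant, \eqref{eq:bsmall} gives
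\[
\mathcal E(u,A)-\mathcal E(u^a,A^a)\le N^{O(1)}\eta .
\]
Write $e^{-i\vartheta}(p-A)u=(p-A^a)u^a+\Omega$, where $\Omega=(p-A)W-au^a$, and expand the energy. The Coulomb and power terms are convex in $\rho$, so they are bounded below by their linearizations. After integration by parts, all linear terms are bounded by $N^{O(1)}(\|W\|_{L^2}+\|a\|_{L^2}+\|\d_ta\|_{H^{-1}})$. Hence
\[
\|\Omega\|_{L^2}^2+\|\nabla a\|_{L^2}^2\le N^{O(1)}(\eta+Q).
\]
Also $\|\nabla W\|_{L^2}\lesssim\|\Omega\|_{L^2}+\|W\|_{L^2}+\|a\|_{L^2}$, because $\|AW\|_{L^2}\lesssim\|W\|_{L^3}$ and $|u^a|\le1$. We conclude that $Y^2\le N^{O(1)}(\eta+Q)$. By \eqref{eq:Q} and Young's inequality,
\begin{equation}\label{eq:YQ}
Y\le N^{O(1)}\eta^{1/2},\qquad Q\le N^{O(1)}\eta^{5/4}.
\end{equation}
Together with \eqref{eq:aL2}, this proves the lemma.
\end{proof}

By Lemma \ref{lem:1} and the Gagliardo--Nirenberg and Hardy inequalities,
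\begin{equation}\label{eq:negl}
\|w\|_{L^4}^2+\|a\|_{L^4}^2+\|w\|_{L^6}^3+\|a\|_{L^6}^3+\|(-\Delta)^{-1}|W|^2\|_{L^\infty}\le N^{O(1)}\eta^{5/4}.
\end{equation}
We call quantities of this size \emph{negligible}. For $n$ large they are smaller than $\mu\omega\delta\eta$, since $\mu\omega\delta\ge N^{-6}$.

\begin{proof}[Proof of Lemma \ref{lem:2}]
We have
\begin{equation}\label{eq:dN}
\begin{aligned}
\N-\N^a={}&-va_3-a\cdot p+a\cdot A^a+\tfrac12|a|^2+(-\Delta_x)^{-1}\big(2\varrho\RE(\bar\psi^aw)+\varrho|w|^2\big)\\
&+\lambda\varrho^{\gamma-1}\big(|\psi^a+w|^{2\gamma-2}-|\psi^a|^{2\gamma-2}\big).
\end{aligned}
\end{equation}
By \eqref{eq:atube} and \eqref{eq:YQ}, $\|a\|_\T\lap\mu\omega\eta/v\le\mu\omega\delta\eta$. The terms $a\cdot p$ and $a\cdot A^a$ thus contribute $\lap\mu\omega\delta\eta$ to $\Gamma$. So does the linear Coulomb term, by \eqref{eq:far}. The term $|a|^2$ and the quadratic Coulomb term are negligible.

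Since $1<2\gamma-2\le2$, the last line of \eqref{eq:dN}, multiplied by $\psi^a$, equals
\[
\nu|\psi^a|^{2\gamma-4}\psi^a\RE(\bar\psi^aw)+O(|w|^2).
\]
Replacing $\psi^a$ by $\psi_0$ costs $\lap\nu\delta\eta+N^{-\infty}$, and $\nu\lesssim\mu\omega$. This gives the last term in \eqref{eq:Gamma}.

It remains to treat $-va_3\psi^a$, which we may replace by $-\psi_0\chi_Nva_3$. In \eqref{eq:a}, the source $\mathsf j_2$ is negligible. By \eqref{eq:j1} and Lemma \ref{lem:self}, the sources $\varrho vf_1$ and $|u^a|^2a$ contribute $\lap\mu\omega\delta\eta$ to $\chi_Nva_3$. So do all terms containing $1-\kappa$. Furthermore $\|G(t)(1-\mathsf M)\|_{L^2\to L^2}\lesssim N^{-1}$ by \eqref{eq:G}, so removing $\mathsf M$ from \eqref{eq:b} costs $\lesssim\varrho v^2\tau_0N^{-1}\eta\lap\mu\omega\delta\eta$. As $G$ is odd in time, what is left of $a$ is
\[
\int_0^t\kappa\,G(t-t')\mathsf j_w\,dt'-\frac12\int_0^T\kappa\,G(t-t')\mathsf j_w\,dt'=\frac12\int_0^T\kappa\,G(|t-t'|)\mathsf j_w\,dt'.
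\]
This proves \eqref{eq:Gamma} with
\[
K(t,t')=\kappa(t,t')\,vv'(\varrho\varrho')^{1/2}\,\chi_N\V_t^{-1}G_{33}(|t-t'|)\V_{t'}\chi_N .
\]
These operators are real and satisfy $K(t,t')^*=K(t',t)$.

We have $\|K\|\lesssim\varrho v^2\tau_0$, which gives the first bound in \eqref{eq:K}. The derivative $\d_t+\d_{t'}$ annihilates $|t-t'|$. On the scalar factors it costs $O(\dot v/v)$. On the translations contained in $\V_t^{-1}$ and $\V_{t'}$, it replaces $G$ by $(v-v')\d_{x_3}G$, whose norm is $O(\dot v\tau_0)$. On the dilations it produces $\frac{\dot v}{2v}(z\d_{x_3}+\frac12)$ on one side of $G$. Since $|z|\lesssim v\tau_0$ on the support of $\chi_N$, the resulting norm is again $O(\dot v\tau_0)$. Thus $\|(\d_t+\d_{t'})K\|\lesssim\dot v\varrho v^2\tau_0$, and $\dot v\lesssim\omega\delta$ gives the second bound.

The estimate for $\|\Gamma\|$ follows from \eqref{eq:K} and \eqref{eq:Gamma}. Finally, the equations for $\psi$ and $\psi^a$ give $\dot\alpha=-i\langle\psi,\Gamma-r\rangle$, that is,
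\[
\frac d{dt}|\alpha|+i\dot\vartheta|\alpha|=-i\langle\psi^a+w,\Gamma-r\rangle .
\]
Since $\N-\N^a$ is symmetric, $\langle\psi^a,\Gamma\rangle$ is real, and \eqref{eq:mod} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:3}]
For $q\in\{1,\gamma-1\}$ and $\sigma\ge0$, let
\[
\Phi_\sigma(t)=\psi_0^q\,\mathcal P_\sigma(t)w(t),\qquad R_\sigma=(i\d_t+\d_\sigma)\Phi_\sigma .
\]
We first show that $\Phi$ almost satisfies the Cauchy--Riemann equation in $(t,\sigma)$.

The choice of $\vartheta$ and the conservation of charge give $\langle w,\psi^a\rangle=-\frac12\|w\|^2+O(N^{-\infty})$. Hence $\|\Pi_0w\|\lap\delta\eta$, and
\begin{equation}\label{eq:Phi}
\|\Phi_0-\psi_0^qw\|\lap\delta\eta,\qquad\|\Phi_\sigma\|\lesssim e^{-\sigma\omega}\eta .
\end{equation}
Next,
\[
R_\sigma=\psi_0^q\,\mathcal P_\sigma(i\d_t-H)w+i\psi_0^q(\d_t\mathcal P_\sigma)w .
\]
Since $\omega v$ is constant, $\d_t\mathcal P_\sigma=-\sigma\dot\omega h_3e^{-\sigma H}$, which has norm $\lesssim(\dot v/v)e^{-\sigma\omega/2}$. The equation for $w$ is
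\[
(i\d_t-H)w=(\N^a-\Lambda)w+(\N-\N^a)w+\Gamma+\dot\vartheta(\psi^a+w)-r .
\]
By Proposition \ref{prop:app}(b), the coefficients of $\N^a-\Lambda$ are $\lap\omega\delta\,e^{R|y|}$ on all of $\R^3$, if the constant $R$ is large enough. By \eqref{eq:dN} and \eqref{eq:negl}, $(\N-\N^a)w$ is negligible in $H^{-1}$. Here we write $a\cdot pw=p\cdot(aw)$, and we bound the power term by $C(|w|^2+|w|^3)$. The remaining terms are $\lap\omega\delta\eta$ in $L^2$, by \eqref{eq:mod}. Therefore \eqref{eq:heat} gives
\begin{equation}\label{eq:CR}
\|R_\sigma\|\lap\omega\delta\eta\,(\sigma\omega)^{-1/2}e^{-\sigma\omega/2},\qquad\int_0^\infty\|R_\sigma\|\,d\sigma\lap\delta\eta .
\end{equation}

Take $q=1$. By \eqref{eq:Phi}, \eqref{eq:K} and \eqref{eq:key}, we may replace $\psi_0w$ by $\Phi_0$ in $I_1$, with an error $\lap N^{-\eps}\eta^2$. Let $\mathsf B_\sigma=(\Phi_\sigma(t),K\Phi_\sigma(t'))$ and $\dot K=(\d_t+\d_{t'})K$. From $\d_\sigma\Phi_\sigma=R_\sigma-i\d_t\Phi_\sigma$ we obtain
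\[
\mathsf B_0=\int_0^\infty\Big\{i(\d_t+\d_{t'})\mathsf B_\sigma-i\big(\Phi_\sigma(t),\dot K\Phi_\sigma(t')\big)-\big(R_\sigma(t),K\Phi_\sigma(t')\big)-\big(\Phi_\sigma(t),KR_\sigma(t')\big)\Big\}\,d\sigma .
\]
Integrate over $[0,t_*]^2$, recalling that $v'\sim v$ where $K\neq0$. The first term leaves only integrals over the four sides of the square. By \eqref{eq:K} and \eqref{eq:Phi}, these are $\lap\mu\omega\cdot\omega^{-1}\eta^2=\mu\eta^2$. By \eqref{eq:K}, \eqref{eq:Phi} and \eqref{eq:CR}, each of the other three terms is
\[
\lap\eta^2\int_0^T\mu\omega\delta\,dt\lap N^{-\eps}\eta^2 .
\]
This proves the bound for $I_1$.

For $I_2$ take $q=\gamma-1$ and $\mathsf B_\sigma=\nu(\Phi_\sigma,\Phi_\sigma)$. Then
\[
\mathsf B_0=\int_0^\infty\big\{i\d_t\mathsf B_\sigma-i\dot\nu(\Phi_\sigma,\Phi_\sigma)-2\nu(R_\sigma,\Phi_\sigma)\big\}\,d\sigma .
\]
Since $\nu\lesssim\mu\omega$ and $|\dot\nu|\lesssim\mu\omega^2\delta$, the same estimates apply.
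\end{proof}

\end{document}
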